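\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hilb}{Hilb}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}[Lemma]{Proposition}

\begin{document}
\title{Gromov-Witten/Pairs correspondence for logarithmic 3-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Gromov-Witten/Pairs descendent correspondence for every nonsingular projective 3-fold relative to every simple normal crossings divisor. No positivity is assumed, and the insertions and boundary conditions are arbitrary. The result follows from an identity in the Chow groups of spaces of 1-cycles, which is proven by induction on the singularities of the cycles.
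\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{Overview}
The Gromov-Witten/Pairs correspondence \cite{MNOP,PT} identifies the stable map and stable pair counts of a 3-fold after the substitution $-q=e^{iu}$. Maulik and Ranganathan \cite{MR2} extended the conjecture to 3-folds with a simple normal crossings boundary. We prove the correspondence in that generality, with descendents.

The closest earlier results are the following.
\begin{enumerate}
\item[$\bullet$] Pandharipande and Pixton \cite{PP} prove the descendent correspondence for even classes on Fano and Calabi-Yau complete intersections in products of projective spaces. They also treat several geometries with nonsingular boundary.
\item[$\bullet$] Pardon \cite{Par} proves the correspondence without descendents or boundary when the anticanonical class is nef.
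\item[$\bullet$] Karpov and Moreira \cite{KM} and Anderson and Joyce \cite{AJ} prove rationality of the descendent stable pairs series under Fano type hypotheses.
\item[$\bullet$] Maulik and Ranganathan \cite{MR3} prove the logarithmic correspondence without descendents for toric pairs.
\end{enumerate}

Our proof has three inputs: the relative theories and degeneration formulas of \cite{Li,LW}, the expansions of \cite{MR1,Ran}, and the equivariant correspondences for local curves and toric 3-folds \cite{BP,MOOP,MPT,OP,PPDC}.

Following Pardon, we compare the two theories on a space of 1-cycles. His transversality theorem, and the dimension count which requires positivity, are not used. Instead, we stratify the cycles by their worst singularities. A weighted blow-up gives the deepest stratum a $\C^*$-stabilizer, and the argument of Atiyah and Bott \cite{AB} reduces the comparison there to a localization calculation. The use of $[\A^1/\C^*]$ is as in the theory of $\Theta$-stratifications \cite{HL}. The weights come from the characteristic exponent familiar in resolution of singularities, see \cite{ATW}.

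\subsection{Logarithmic descendent theories}
Let $X$ be a nonsingular projective 3-fold and $\partial X$ a simple normal crossings divisor. As in \cite{MR1}, we blow up strata if necessary so that intersections of components are connected. Fix a nonzero curve class $\beta$, and put $d_\beta=\int_\beta c_1(X)$.

Let $\mu=(\mu_1,\ldots,\mu_\ell)$ be a list of positive integers, each assigned to a component of $\partial X$. The parts assigned to a component must sum to its degree on $\beta$. Let $\mathsf{Ev}_\mu$ be the product of the $\ell$ assigned components. A {\em boundary condition} is a rational cohomology class $\eta$ on any logarithmic blow-up of $\mathsf{Ev}_\mu$.

Logarithmic stable maps \cite{Ran} with ordered contact points, possibly disconnected domains, and no contracted connected components give the series
$$\mathsf{Z}'_{\mathsf{GW}}\Big(X|\partial X;u\ \Big|\ \prod_i\tau_{k_i}(\gamma_i)\ \Big|\ \mu,\eta\Big)_\beta\,.$$
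Genus $g$ has weight $u^{2g-2}$, and $\tau_k(\gamma)=\psi^k\,\mathrm{ev}^*\gamma$. Logarithmic stable pairs \cite{MR1,MR2} give a series $\mathsf{Z}_{\mathsf P}$ in which Euler characteristic $\chi$ has weight $q^\chi$. There $\tau_k(\gamma)$ is the slant product of $\mathrm{ch}_{k+2}$ of the universal sheaf with $\gamma$. The class $\eta$ is imposed through the logarithmic Nakajima correspondence of \cite{MR2}. We normalize the correspondence by $\prod\mu_i^{-1}$, without a sign, as in \cite{PP}.

\subsection{Descendent correspondence}
Let $\wt{\mathsf K}_{\alpha,\wh\alpha}\in\Q[i,c_1,c_2,c_3]((u))$ be the universal matrix of \cite{PPDC}, with the $c_j$ specialized to the Chern classes of $T_X(-\log\partial X)$. Define
\begin{equation}\label{bar}
\overline{\prod_{i=1}^n\tau_{\alpha_i-1}(\gamma_i)}
=\sum_{P}\pm\prod_{S\in P}\ \sum_{\wh\alpha}
\tau_{\wh\alpha}\Big(\wt{\mathsf K}_{\alpha_S,\wh\alpha}\prod_{i\in S}\gamma_i\Big).
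\end{equation}
Here $P$ runs over the set partitions of $\{1,\ldots,n\}$, and the sign comes from reordering the odd classes. The symbol $\tau_{\wh\alpha}(\gamma)$ denotes $\prod_j\psi_j^{\wh\alpha_j-1}$ times the pull-back of $\gamma$ supported on the small diagonal of the logarithmic product of $\ell(\wh\alpha)$ copies of $X$. For nonsingular $\partial X$, this is the rule of \cite[Section 1.3]{PP}.

\begin{Theorem}\label{main}
For all $X$, $\partial X$, $\beta$, $\mu$, $\eta$ as above and all $\gamma_i\in H^*(X,\Q)$, the stable pairs descendent series is the Laurent expansion of a rational function of $q$, and
\begin{multline*}
(-q)^{-d_\beta/2}\,\mathsf{Z}_{\mathsf P}\Big(X|\partial X;q\ \Big|\ \prod_i\tau_{\alpha_i-1}(\gamma_i)\ \Big|\ \mu,\eta\Big)_\beta\\
=(-iu)^{d_\beta+\ell(\mu)-|\mu|}\,\mathsf{Z}'_{\mathsf{GW}}\Big(X|\partial X;u\ \Big|\ \overline{\prod_i\tau_{\alpha_i-1}(\gamma_i)}\ \Big|\ \mu,\eta\Big)_\beta
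\end{multline*}
for $-q=e^{iu}$.
\end{Theorem}

Theorem 1 of \cite{PP} is the case where $\partial X$ is empty, the $\gamma_i$ are even, and $X$ is one of the complete intersections above. The case of nonsingular $\partial X$ is Conjecture 4 of \cite{PP}.

\subsection{Plan of the paper}
In Section \ref{cycles}, we state a correspondence on spaces of cycles, Theorem \ref{cyc}. The 3-folds there have only double points, but are not required to be proper. The complement of the codimension 2 strata in a logarithmic expansion is of this form. Expansions are discussed in Section \ref{expansions}.

The invariant used in the induction is defined in Section \ref{sing}, and the weighted blow-up is constructed in Section \ref{magn}. Descendents are treated in Section \ref{desc}. Sections \ref{points} and \ref{curves} concern the exceptional components of the blow-up. Both theorems are proven in Section \ref{proofs}.

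\section{Theories over the space of cycles}\label{cycles}

\subsection{Conventions}
Stacks are of finite type over $\C$ and have affine stabilizers. We use the Chow groups $A(-)$ of \cite{Kr} with complex coefficients. Push-forward along proper morphisms of Deligne-Mumford type is constructed in \cite[Appendix B]{BS}. Universal homeomorphisms do not change these groups, so spaces of cycles and their strata may be taken seminormal.

Let $\Theta=[\A^1/\C^*]$, with coordinate $\ep$ and equivariant parameter $\lambda$. For a stack over $\Theta$, a subscript $0$ denotes the fiber $\ep=0$, and $\ep^!$ is the Gysin map to that fiber.

\subsection{Double point families}
A {\em double point family} is a flat, relatively quasi-projective morphism $Y\to B$, with a boundary divisor $D$, which has the following \'etale local models:
\begin{enumerate}
\item[$\bullet$] $\A^3_B$ with coordinates $x=(x_1,x_2)$ and $f$, where $D$ is empty or $\{f=0\}$,
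\item[$\bullet$] $\{vw=t\}\subset\A^4_B$ with coordinates $x,v,w$, where $D$ is empty and $t$ is a function on the base.
\end{enumerate}
We require that, after a proper surjective base change, the functions $t$ can be taken from a finite list of sections of line bundles on $B$. This holds for every family constructed below. The fibers need not be proper or connected. Points outside $D$ and the double locus are {\em interior}.

Let $\cZ(Y)\to B$ be the relative Chow space of effective 1-cycles $z$ satisfying three conditions. The support is proper. No component lies in $D$ or in the double locus. At each double point, the parts of $z$ on the two branches have the same intersection number with the double locus. We always work on an open substack $\cZ$ of finite type. Define
$$\cZ_\mu=\Big\{(z,y_1,\ldots,y_\ell)\ \Big|\ z\in\cZ,\ z\cdot D=\sum\mu_iy_i\Big\},$$
which is finite over $\cZ$. The subscript $\mu$ will usually be omitted.

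\subsection{The two classes}\label{classes}
Call $Y$ {\em uniform} if, locally on $B$, the double locus is a disjoint union of closed subsets, along each of which the branches are distinguished and one function $t$ serves for all charts. For uniform $Y$, we have the moduli spaces of stable maps and stable pairs on expansions along $D$ and the double locus \cite{Li,LW}. Consider the open parts lying over $\cZ$.

The fibers of $Y$ need not be proper for this purpose. The support of a limit is prescribed by its cycle, and all curves in the inserted $\PP^1$-bundles lie over the finitely many points where the cycle meets the divisors. The valuative arguments of \cite{Li,LW} therefore show that both moduli spaces are proper over $\cZ$. The obstruction theories depend only on a neighborhood of the support.

Let $p_1,\ldots,p_n$ be sections of the interior of $Y$, and fix integers $\alpha_i\geq1$. On the stable pairs side, insert $\prod\mathrm{ch}_{\alpha_i+1}(Lp_i^*\mathbb F)$, where $\mathbb F$ is the universal sheaf, and apply the Nakajima correspondence between $\Hilb(D/B)$ and $D^\ell$. On the stable maps side, insert \eqref{bar} with $\gamma_i=[p_i]$. Thus a block $S$ contributes the class on $B$ of the diagonal $\{p_i=p_j:i,j\in S\}$, Chern classes of the tangent space at the common point, and descendents of that point. Markings of this kind for stable pairs are used in \cite{Ob}.

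For integral $B$, push both virtual classes forward to $\cZ_\mu$, form the generating series, and multiply by the prefactors of Theorem \ref{main}. Here $d_\beta$ is $|\mu|$ plus the degree of the relative logarithmic tangent bundle. We obtain
$$\mathsf P_\mu\in A(\cZ_\mu)((\,(-q)^{1/2})),\qquad \mathsf G_\mu\in A(\cZ_\mu)((u)).$$
Both have the following properties.
\begin{enumerate}
\item[(F1)] They are bivariant classes for $\cZ_\mu\to B$ and are compatible with open restriction. Disjoint unions of families give products.
\item[(F2)] If $Y$ is obtained from $Y'$ by gluing two copies of a family of surfaces $E$ in the boundary, then
$$\mathsf G_\mu(Y)=\sum_\nu\frac{(-1)^{\ell(\nu)}\prod\nu_i}{|\mathrm{Aut}\,\nu|}\ \mathrm{gl}_*\,\Delta_{E^{\ell(\nu)}}^!\,\mathsf G_{\mu,\nu,\nu}(Y'),$$
and the identical formula holds for $\mathsf P$.
\item[(F3)] Replacing $Y$ by an expansion along $D$ and the double locus changes neither the space of cycles nor the classes.
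\end{enumerate}
Properties (F1) and (F3) hold because the virtual classes are virtual pull-backs \cite{Man} from stacks of expansions, and a further expansion changes the universal such stack by a proper birational morphism. Property (F2) is the degeneration formula of \cite{Li,LW}. For stable pairs, we also use the decomposition of the diagonal of the Hilbert scheme into Nakajima correspondences \cite{dCM}. That decomposition is an identity of top dimensional cycles on $\Hilb\times_{\mathrm{Sym}}\Hilb$, so it is \'etale local and holds for every smooth family $E$. The prefactors convert the usual gluing factors $u^{2\ell(\nu)}$ and $(-1)^{|\nu|-\ell(\nu)}q^{-|\nu|}$ to the same sign.

If $Y$ is not uniform, blow up the integral base and take square roots, so that the functions $t$ are squares of functions which are locally totally ordered by divisibility. Insert $\PP^1$-bundles at the corresponding depths on both sides of each double point. The result is uniform, and we define the classes of $Y$ by push-forward. Two choices have a common refinement after a further such base change. Hence, by (F3), the classes are well-defined and again satisfy (F1)--(F3).

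\subsection{The discrepancy}
Let $K=\C((-q)^{1/2})$ be the field of rational functions in $(-q)^{1/2}=e^{iu/2}$. For a complex vector space $V$, put
$$\mathsf Q(V)=\frac{V((\,(-q)^{1/2}))\oplus V((u))}{V\otimes K}\,,$$
where $V\otimes K$ is embedded by its two expansions. The functor $\mathsf Q$ is exact and takes values in $K$-vector spaces. Excision sequences and injections of Chow groups therefore remain so after applying $\mathsf Q$. The {\em discrepancy} is
$$\delta(Y)=(\mathsf P_\mu,\mathsf G_\mu)\in\mathsf Q(A(\cZ_\mu)).$$
It vanishes exactly when both series are expansions of a single element of $A(\cZ_\mu)\otimes K$.

\begin{Theorem}\label{cyc}
The discrepancy vanishes for every double point family over an integral base, for all boundary conditions and descendents.
\end{Theorem}

By (F1), vanishing may be checked after a proper surjective base change or after passing to an affine bundle over the base. Vanishing over a smooth base implies vanishing after every base change, by Gysin pull-back along the graph. By (F2), if the discrepancies of several families vanish after every base change, then so does the discrepancy of any family glued from them.

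\subsection{Localization}
A {\em cone} is an affine morphism $\cZ\to F$ with a $\C^*$-action which contracts $\cZ$ to $F$. Localization \cite{EG,Kr} inverts the push-forward from $F$ and gives the equivariant Segre class
$$\Loc:A^{\C^*}(\cZ)\to A(F)((\lambda^{-1})).$$
It is compatible with (F1) and (F2), with the Euler class of the moving part of the diagonal appearing in (F2). It is constant in families over $\A^1$ with fixed locus $F\times\A^1$. We apply $\mathsf Q$ to each coefficient of $\lambda$ separately.

\begin{Lemma}\label{inj}
Let $W'$ be a closed invariant substack of a cone $\cZ\to F$ which is a bundle of affine spaces over $F$. The composition of $A^{\C^*}(W')\to A^{\C^*}(\cZ)$ with $\Loc$ is injective.
\end{Lemma}

\begin{proof}
We have $A^{\C^*}(W')=A(F)[\lambda]$. The composition is division by the Euler class of the normal bundle of $F$ in $W'$.
\end{proof}

The toric results we require are the following. The fully $(\C^*)^3$-equivariant stable pairs series are rational and satisfy the correspondence for
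\begin{enumerate}
\item[$\bullet$] the capped edge, which is $\OO(k_1)\oplus\OO(k_2)\to\PP^1$ relative to the fibers over $0$ and $\infty$ \cite{MOOP,MPT},
\item[$\bullet$] the capped vertex with up to three legs and with descendents of the fixed point \cite[Theorem 8]{PPDC}.
\end{enumerate}

\begin{Lemma}\label{toric}
Consider the following geometries:
\begin{enumerate}
\item[(i)] $\OO(k)^{\oplus2}\to\PP^1$, relative either to the fibers over $0$ and $\infty$, or to the fiber over $\infty$ with descendents at the origin over $0$,
\item[(ii)] $\PP^3$ relative to the plane at infinity, with descendents at the origin.
\end{enumerate}
Let $\C^*$ act through the torus so that $\cZ_\mu$ is a cone whose fixed locus is a point or a product of copies of $\C^2$ or $\PP^2$. Then $\Loc\delta=0$. The same holds for bundles of these geometries with connected structure group commuting with $\C^*$.
\end{Lemma}

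\begin{proof}
Flag bundles and affine bundles reduce the structure group to the torus. The torus equivariant Chow ring of the $\C^*$-fixed locus is torsion free, so it suffices to compare the contributions of each torus fixed cycle. By capped localization \cite{MOOP,PPDC}, such a contribution is obtained by gluing capped edges and at most one capped vertex.
\end{proof}

\subsection{A vanishing principle}
\begin{Lemma}\label{AB}
Let $\wt\cZ$ be a stack over $\Theta$, and let $\wt W\cong W\times\Theta$ be a closed substack for which $A(\wt W_0)\to A(\wt\cZ_0)$ is injective. Let $\mathsf e$ be an operational class on $\wt\cZ_0$ whose restriction to $\wt W_0$ is a polynomial in $\lambda$ with invertible leading coefficient. If $\wt\delta\in\mathsf Q(A(\wt\cZ))$ vanishes on the complement of $\wt W$ and $\mathsf e\cdot\ep^!\wt\delta=0$, then $\wt\delta=0$.
\end{Lemma}

\begin{proof}
By excision, $\wt\delta$ is the push-forward of a class $\delta'$ on $\wt W$. By injectivity, $\mathsf e\cdot\ep^!\delta'=0$. Multiplication by $\mathsf e$ is injective on $A(\wt W_0)=A(W)[\lambda]$, and $\ep^!:A(\wt W)\to A(\wt W_0)$ is an isomorphism. Hence $\delta'=0$.
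\end{proof}

\section{Expansions}\label{expansions}

Let $Y\to B$ be a simple normal crossings pair over a point, or a family which is smooth over the pull-back of a toroidal degeneration along a flat morphism $B\to\Theta$. In the second case, we allow further double points and boundary away from the strata to be blown up.

Subdivisions of the tropicalization of $Y$ define expansions. Deleting the strata of codimension at least 2 from the fibers of a family of expansions gives a double point family. A cycle in its cycle space has a {\em tropical curve}. The vertices and edges are the strata met by the cycle, and the edges are weighted by intersection numbers. We erase each 2-valent vertex at which the cycle is a union of fibers of an inserted $\PP^1$-bundle.

\begin{Proposition}\label{exp}
Let $\cZ^c$ be a finite type stack of proper cycles on $Y$, with no transversality required along the toroidal strata. Suppose only finitely many combinatorial types of tropical curves occur over $\cZ^c$. Then there are a smooth Artin fan $\mathsf E$ over the point or over $\Theta$, a double point family $\wh Y$ of expansions over the pull-back $\wh B$ of $\mathsf E$, and an open substack $\wh\cZ\subset\cZ(\wh Y)$ such that
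$$\wh\cZ\to\cZ^c$$
is proper and of Deligne-Mumford type. In the second case, it is an isomorphism over $\ep\neq0$. Finitely many marked points may be included and kept in the interior.
\end{Proposition}

\begin{proof}
This is the construction of \cite{MR1}, applied to the cycle of a subscheme only. The tropical curves of the given types are parameterized by finitely many cones. After projective subdivisions and changes of lattice, these form a smooth cone complex. The universal tropical curve is then contained in the 1-skeleton of a family of subdivisions which is combinatorially flat with reduced fibers. This defines $\mathsf E$ and $\wh Y$. Marked points are treated as vertices which are never erased.

Let $\wh\cZ$ consist of the cycles whose tropical curve is the one parameterized by the corresponding cone. A limit of unions of fibers is a union of fibers, so the condition is open. A one parameter subgroup of the automorphism group of the expansion moves a vertex which has not been erased, and cannot preserve the cycle and the markings there. Hence the relative stabilizers are finite.

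Over a valued field, the closure of a curve in an expansion meets the strata in the expected dimension exactly when the 1-skeleton contains its tropicalization \cite{Tev,MR1}. Apply this to each component of the generic expansion. The tropicalization determines a unique point of the cone complex. After a finite field extension, that point determines the extension of the map to $\mathsf E$, and the closure of the cycle is the unique limit in $\wh\cZ$. The valuative criterion follows.
\end{proof}

\section{Singularities of cycles}\label{sing}

\subsection{Size and slope}
A {\em site} of $z\in\cZ(Y)$ is a point of its support, together with a choice of branch of $Y$ if the point is a double point. A site which is not interior is {\em divisorial}. The {\em size} of an interior site is the multiplicity of $z$. The size of a divisorial site is the local intersection number with $D$ or with the double locus. A cycle has {\em level} $m$ if all its sites have size at most $m$.

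At a site of size $m$, choose coordinates $(x,f)$ on the branch. Take $f$ to be an equation of the divisor at a divisorial site, and generic at an interior site. Locally, $z$ is finite of degree $m$ over the $f$-line. Nearby cycles are finite of degree $m$ over that line, or over the curve $vw=t$. Hence having level $m$ is an open condition.

Write $z$ as an $m$-valued function $x^{(1)}(f),\ldots,x^{(m)}(f)$, with mean $\gamma(f)$. For a variable linear form $l$, put
$$\prod_{i=1}^m\Big(T-l\big(x^{(i)}-\gamma\big)\Big)=T^m+\sum_{j\geq2}c_j(f,l)\,T^{m-j}.$$
The {\em slope} of the site is
$$\sigma=\min_j\frac{\ord_fc_j}{j}=\min_i\ \ord_f\big(x^{(i)}-\gamma\big)\ \in\ \tfrac1{m!}\mathbb Z_{>0}\cup\{\infty\}.$$
If all the $x^{(i)}$ agree with a regular function to some order, so does their mean. Thus $\sigma$ is the greatest order of contact of all branches of $z$ with one nonsingular curve transverse to $f=0$. The slope, and the $(\lceil\sigma\rceil-1)$-jet of that curve, do not depend on the coordinates. Interior sites have $\sigma\geq1$. The slope is infinite exactly when $z$ is locally $m$ times a nonsingular transverse curve.

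\subsection{The invariant}
Fix $m\geq1$, and suppose all cycles in $\cZ$ have level $m$. Fix a line bundle $L$ on $Y$ which has positive degree on every component of multiplicity $m$ of these cycles.

For $z\in\cZ$, let $\Gamma$ be the union of the components of multiplicity $m$. It is a nodal curve transverse to the divisors. It meets the rest of $z$ only at double points of $Y$ where the other branch has finite slope. A connected component of $\Gamma$ is {\em isolated} if it meets neither $D$ nor the rest of $z$. Define
$$\iota(z)=(e_0,e_1,h_0,h_1),$$
where
\begin{enumerate}
\item[$\bullet$] $e_0$ is the $L$-degree of the isolated components, and $e_1$ is the $L$-degree of $\Gamma$,
\item[$\bullet$] $h_0$ is the sum of the finite slopes of the divisorial sites of size $m$,
\item[$\bullet$] $h_1$ is the sum of the squares of the finite slopes of the interior sites of size $m$.
\end{enumerate}
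The lexicographic order on the possible values is a well-ordering. We have $\iota(z)=0$ exactly when $z$ has level $m-1$. The {\em center} of $z$ consists of $\Gamma$ and of the sites of size $m$ and finite slope, with their slopes and jets.

\begin{Lemma}\label{usc}
The function $\iota$ is upper semicontinuous. In a family with constant $\iota$, the center varies in a flat family with constant slopes.
\end{Lemma}

\begin{proof}
The function is constructible. Let $z$ specialize to $z_0$. The limit of $\Gamma$ is reduced and contained in $\Gamma_0$, since $z_0$ has level $m$. For the same reason, isolated components have isolated limits. Hence $(e_0,e_1)$ does not drop, and equality means that $\Gamma_0$ is the limit of $\Gamma$.

Suppose equality holds. Distinct divisorial sites of size $m$ and finite slope specialize to distinct such sites, and the orders of the $c_j$ do not drop. So $h_0$ does not drop, and equality gives a bijection which preserves slopes.

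Suppose $h_0$ is also constant. At a site of $z_0$ of size $m$ and finite slope $\sigma$, some $c_j$ has order exactly $j\sigma$. By counting its zeros, the slopes of the sites of size $m$ which converge to the site sum to at most $\sigma$. In particular, no interior site of size $m$ converges to a divisorial one. Moreover, $h_1$ does not drop, and equality again gives a bijection which preserves slopes. Finally, $\Gamma$ and the jets are locally given by the mean $\gamma$, which is regular in families.
\end{proof}

\section{Magnification}\label{magn}

\subsection{Overview}
Let $\iota_0>0$ be the maximum of $\iota$ on $\cZ$, and let $W\subset\cZ$ be the closed locus where it is attained. We enlarge the base so that the centers of the cycles of $W$ can be blown up, and we verify the geometric hypotheses of Lemma \ref{AB}. There are no descendents in this section.

After blowing up $B$, we may assume $(Y,D)$ has a flat projective closure. Choose $a>0$ such that $a/\sigma$ is an integer for every finite slope occurring in $W$. Give $x$ weight $a$ and give $f$ weight $b=a/\sigma$. Along $\Gamma$, put $b=0$. At a double point, let $b$ and $c$ be the weights of $v$ and $w$ determined by the two branches.

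\subsection{The stack of magnifications}
Let $S$ be a scheme over $B\times\Theta$. Consider the graded algebras
\begin{equation}\label{models}
\frac{\OO_S[s,\ep',x',f']}{(s\ep'-\ep)}\,,\qquad
\frac{\OO_S[s,\ep',x',v',w']}{(s\ep'-\ep,\ v'w'-t'\ep'^{\,b+c})}\,,
\end{equation}
where $t'\in\OO_S$. The degrees of $s,\ep',x',f',v',w'$ are $-1,1,a,b,b,c$. The degree 0 parts are the local models of $Y$, by
$$x=s^ax',\quad f=s^bf',\quad v=s^bv',\quad w=s^cw',\quad t=\ep^{b+c}t'.$$
A {\em magnification} is a proper morphism to $Y_S$ which is an isomorphism away from a subset proper over $S$, and is \'etale locally the stack-theoretic Proj of one of the algebras \eqref{models} along that subset. The line bundle $\OO(1)$, the sections $s$ and $\ep'$, and the lift $\{f'=0\}$ of $D$ are part of the data. Where $\ep\neq0$, a magnification is trivial.

By Lemma \ref{usc}, the centers define a magnification over $W\times\Theta$. We take coordinates with $\gamma=0$ and put $t'=0$.

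\begin{Lemma}\label{stack}
There is an integral stack $\wt B$, flat over $\Theta$ and equal to $B$ over $\ep\neq0$, which is a substack of the stack of magnifications and contains the image of $W\times\Theta$.
\end{Lemma}

\begin{proof}
Extend magnifications trivially to the projective closure of $Y$. Flat proper polarized cyclotomic stacks form an algebraic stack \cite{AH}. So do such stacks together with a map to the closure of $Y$, a flat closed substack over $D$, and sections $s,\ep'$ with product $\ep$. The trivial magnifications form an open substack isomorphic to $B$. Take its closure. We need only show that the local forms \eqref{models} are open conditions on the closure, where $\ep$ is not a zero divisor.

The local cohomology of the algebras \eqref{models} along the irrelevant ideal lies in negative degrees. Hence the direct images of $\OO(j)$ for $j\geq0$ are flat and commute with base change, and the generators lift to any deformation. In the first model, the lifts are again coordinates. In the second, the equivariant Morse lemma puts the deformed equation in the form $v'w'=g(x',s,\ep')$. Comparing singular loci where $s\neq0$ shows that $s^{b+c}g$ is a unit times $t$. Setting $x'=0$ gives $t=\ep^{b+c}t'$. Since $s$ is not a zero divisor, $g$ is a unit times $t'\ep'^{\,b+c}$. We may take for $\wt B$ any sufficiently large open substack of finite type.
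\end{proof}

Take the relative coarse space of the universal magnification. Delete the closed set where $s$, $\ep'$, and all those of $f',v',w'$ which have positive degree vanish. At an interior site of slope 1, where the magnification is an ordinary blow-up, delete nothing. Call the resulting family $\wt Y\to\wt B$.

A fiber over $\ep=0$ consists of the {\em main part} $\{\ep'=0\}$ and the {\em bubbles} $\{s=0\}$.
\begin{enumerate}
\item[$\bullet$] Over a site of finite slope, the bubble is $\A^3$ with coordinates $(x',f')$, joined to the main part along a divisor at infinity.
\item[$\bullet$] Over $\Gamma$, the bubble is an affine $\C^2$-bundle disjoint from the main part.
\item[$\bullet$] At a double point of $Y$, the two bubbles are joined by the equation $v'w'=t'$. They are smoothed together if $t'\neq0$.
\end{enumerate}
The local automorphisms of \eqref{models} at $\ep=0$ add to $x'$ a function of lower weight, and add a constant to $f'$ at an interior site. We call them {\em translations}. Two magnifications at $\ep=0$ with the same center and the same $t'$ are locally isomorphic, so they differ by a torsor of translations.

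\subsection{Quotient singularities}\label{quot}
The chart $f'\neq0$ of $\wt Y$ is the quotient of $\{s\ep'=\ep\}\times\A^2$ by the cyclic group of order $b$, acting with weights $(1,-1,-a,-a)$. The charts $v'\neq0$ and $w'\neq0$ have the same form. The quotient has only double points, except at the origin when $\sigma$ is not an integer. We call such an origin a {\em special point}. The {\em degree} of a cycle there is its local degree over the $f$-line. We only consider cycles for which the degrees on the two sides agree.

Replace $x$ by $x/f^{\lfloor\sigma\rfloor}$ in the chart, so that $0<a<b$. The ideal $(x',s^{b-a},\ep'^{\,a})$ is generated by all semi-invariants of weight $-a$, so it does not depend on the coordinates. Its normalized toric blow-up is a toroidal degeneration. In the plane of valuations of $(f,x)$, the tropical fiber is the triangle with vertices
$$O=(0,0),\qquad P=(b,a),\qquad (a,a).$$
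The vertex $O$ is the main part, and $P$ is the bubble.

\begin{Lemma}\label{triangle}
Let a cycle on an expansion push forward to a cycle of degree $m'$ at a special point. All its sites over that point have size at most $m'$. Only finitely many combinatorial types of tropical curves occur for fixed $m'$.
\end{Lemma}

\begin{proof}
Let $\phi$ be a generic linear combination of $x_1,x_2,f,\ep^a$. After rescaling, $f$ and $\phi$ are nonzero rational functions on each curve contracted to the special point. Take the part of the tropical curve over that point. Add an upward ray for each zero of $\phi$ off the double locus, and extend the edges ending at $O$ and $P$ to rays. Principal divisors have degree 0, so the result is a balanced plane tropical curve.

Its degree is the sum of $\max(0,-k_1,-k_2)$ over the weighted directions $(k_1,k_2)$ of the rays. The upward rays and the rays through $P$ contribute 0. The rays through $O$ have slope between $0$ and $1$, and contribute their total horizontal weight $m'$. The Newton polygon therefore fits in the standard triangle of side $m'$. This bounds the combinatorial types and shows that every edge has weight at most $m'$.

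The interior of each component of the expansion is open in the $\PP^3$ with rescaled affine coordinates $(f,x)$. The degree of the cycle in that $\PP^3$ is given by the same sum over the edges at the vertex. It is at most $m'$, since the polygon of the vertex fits in the same triangle. So all multiplicities are at most $m'$.
\end{proof}

We apply Proposition \ref{exp} at each special point, and define $\mathsf P$, $\mathsf G$, and $\delta$ for $\wt Y$ by push-forward from $\wh\cZ$. Since $\mathsf E\to\Theta$ is flat, (F1) still holds. Property (F2) holds for double divisors which contain no special point.

\subsection{The magnified stratum}
Let $\wt\cZ$ be the following open substack of the space of cycles on $\wt Y$. The image cycle in $Y$ must lie in $\cZ$. Over $\ep=0$, we impose three further conditions:
\begin{enumerate}
\item[$\bullet$] the center of the magnification has the numerical type of a center occurring in $W$,
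\item[$\bullet$] the cycle has degree $m$ in each bubble,
\item[$\bullet$] the sizes of the sites of the main part, and the degrees at the special points, are less than $m$.
\end{enumerate}
Over $\ep\neq0$, we have $\wt\cZ=\cZ$. Pull $L$ back from $Y$, define $\iota$ on $\wt\cZ$ by ignoring the special points, and let $\wt W=\{\iota=\iota_0\}$. By Lemma \ref{triangle}, a cycle of $\wh\cZ$ has level $m$ and has the same invariant as its image.

\begin{Proposition}\label{stratum}
We have $\iota\leq\iota_0$ on $\wt\cZ$. Moreover, $\wt W\cong W\times\Theta$, and $A(\wt W_0)\to A(\wt\cZ_0)$ is injective.
\end{Proposition}

\begin{proof}
Let $z\in W$. The closure of the constant family $z$ in its own magnification has a limit at $\ep=0$ which we call the {\em homogeneous lift}. It consists of the strict transform of $z-m\Gamma$, of $m$ times the zero section over $\Gamma$, and of the weighted tangent cone at each site of finite slope. By the definition of slope, none of these cones is $m$ times a section. So the lift lies in $\wt\cZ$. We obtain a morphism $W\times\Theta\to\wt W$.

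Conversely, consider a cycle of $\wt\cZ_0$. At a site of finite slope, its main part contracts to an $m$-valued function with $x=O(f^\sigma)$. By the last condition defining $\wt\cZ$, the slope is exactly $\sigma$. The image $z$ in $Y$ therefore lies in $W$ and has the given center.

The bubble part of the cycle has the same leading terms as the homogeneous lift of $z$. In the bubbles over $\Gamma$ and over the divisorial sites, its mean is a section with prescribed leading terms. Such a section determines the torsor of translations up to unique isomorphism. In the bubbles over interior sites, choose a trivialization of the torsor, which is an iterated affine bundle of choices. The remaining data are $z$, the parameters $t'$ at the double points with a branch of finite slope, and the coefficients of lower weight in the Chow forms of the bubble cycles. The latter two have $\C^*$-weights of one sign. Hence an iterated affine bundle over $\wt\cZ_0$ has the form $[\cZ'/\C^*]$ for a cone $\cZ'\to W$.

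Every cycle of $\cZ'$ specializes to a homogeneous lift, so $\iota\leq\iota_0$ by Lemma \ref{usc}. If equality holds, the whole center persists. Then these $t'$ vanish, the cycle over $\Gamma$ is $m$ times a section, and each remaining bubble contains a site of size $m$ and slope $\sigma$. At that site, $c_j$ has order at least $j\sigma$ and degree at most $j\sigma$, so it is homogeneous. For an interior site of slope 1, we use instead that a curve of degree $m$ in $\PP^3$ with an $m$-fold point is a cone. Thus the cycle is the image of the homogeneous lift under a unique translation.

It follows that $W\times\Theta\to\wt W$ is an equivalence on geometric points. It has a retraction given by the image in $Y$, so it is a universal homeomorphism. The preimage of $\wt W_0$ in $\cZ'$ is the bundle of translations at the interior sites. Injectivity follows from Lemma \ref{inj}.
\end{proof}

\section{Descendents}\label{desc}

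\begin{Proposition}\label{descendents}
If Theorem \ref{cyc} holds without descendents for cycles of level $m$, then it holds with descendents for cycles of level $m$.
\end{Proposition}

\begin{proof}
We use induction on the maximum of the upper semicontinuous function
$$\kappa(z)=\Big(\sum_i\mathrm{mult}_{p_i}z,\ \#\{i<j\mid p_i=p_j\}\Big).$$
If the first entry is 0 and $n>0$, both classes vanish. Otherwise, let $W$ be the locus where $\kappa$ is maximal. The pattern of coincidences among the $p_i$ and the multiplicities at the $p_i$ are locally constant on $W$.

For each pattern occurring in $W$, take the deformation of $B$ to the normal cone of the locus with exactly that pattern, and divide by $\C^*$. Glue these stacks along their common open part $B$ to obtain $\wt B\to\Theta$. Over $\ep=0$, blow up one section from each group of coincident sections. The result $\wt Y$ is a double point family with a bubble $\PP^3$ for each group. All the sections lift to the affine parts of the bubbles, with the chosen ones at the origins.

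Let $\wt\cZ$ consist of $\cZ$ and of the cycles over $\ep=0$ whose images lie in $W$. This is open, since the multiplicity of the image at a section is the degree in the bubble. Those degrees are at most $m$, so all cycles have level $m$. Scaling the bubbles exhibits $\wt\cZ_0$ as the quotient by $\C^*$ of a cone over $W$. On this cone, $\kappa$ is maximal only when all sections are at the origins and each bubble cycle is a union of lines through the origin. That is the vertex of the cone. So the maximal locus is $\wt W=W\times\Theta$, and Lemma \ref{inj} gives the injectivity required in Lemma \ref{AB}. The discrepancy vanishes off $\wt W$ by induction.

It remains to prove vanishing over $\ep=0$. The main part has no descendents, so its discrepancy vanishes by hypothesis. A bubble with $k$ sections is pulled back from the smooth base $[(\C^3)^{k-1}/\mathrm{GL}_3]$. There, by induction, its discrepancy is supported on the vertex of the cone. Its localization is that of Lemma \ref{toric}(ii), divided by the Euler class of $(\C^3)^{k-1}$. By Lemma \ref{inj}, the discrepancy of the bubble vanishes. Now (F2) and Lemma \ref{AB} give $\delta(\wt Y)=0$. Restrict to $\ep\neq0$.
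\end{proof}

\section{Bubbles over points}\label{points}

\subsection{The induction hypothesis}
In Sections \ref{points} and \ref{curves}, we assume:
\begin{enumerate}
\item[(H)] Theorem \ref{cyc} holds with descendents at level $m-1$. It holds without descendents at level $m$ whenever $\iota<\iota_0$ on $\cZ$.
\end{enumerate}
Let $S\to\wt B$ be an integral stack on which $\ep$ vanishes, as do the parameters $t'$ at all double points with a branch of finite slope. Cut $\wt Y_S$ along the corresponding double divisors $v'=w'=0$. The result is the disjoint union of the bubbles over $\Gamma$ and a family $R$. The family $R$ consists of the main part and the bubbles over the sites of finite slope. A bubble over a divisorial site has boundary $f'=0$.

\begin{Proposition}\label{pointbubble}
On the cycles coming from $\wt\cZ$, we have $\delta(R)=0$.
\end{Proposition}

The proof occupies the rest of the section.

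\subsection{Reduction to a localized class}
After a finite cover and an affine bundle, the sites are labelled and the translation torsors are trivial. The family $R$ and its expansions then depend only on the center and on the line bundle defined by $S\to B\C^*$. We may therefore work over $S\times B\C^*$, where $\C^*$ acts on each bubble with weights $a$ and $b$.

The space of cycles is a cone over the space $F$ of main parts. By the proof of Proposition \ref{stratum}, we have $\iota<\iota_0$ except possibly on the translates of homogeneous cycles. These form a bundle of affine spaces over $F$. By (H) and Lemma \ref{inj}, it suffices to prove
$$\Loc\delta(R)=0.$$

\subsection{Integral slopes}
A bubble of integral slope has no special point, so we may cut along its divisor at infinity. It is $\PP^3$ if the site is interior of slope 1. Otherwise, it is $\OO(\sigma)^{\oplus2}\to\PP^1$, relative to one or two fibers. The fixed cycles are determined by their contact points at infinity, so Lemma \ref{toric} applies. By (F2), we may remove these bubbles from $R$, leaving a boundary on the main part.

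\subsection{Fractional slopes}
Consider a bubble of slope $\sigma=k+\sigma_0$, with $k$ an integer and $0<\sigma_0<1$. Degenerate the $f'$-line to the normal cone of the origin, with parameter $\rho$. Use the fiber coordinate $x'/f'^{\,k}$ on the old component and $x'/\rho^k$ on the new one. Nothing changes near infinity. The bubble breaks into a bubble of slope $\sigma_0$ with boundary $f'=0$, and a copy of $\OO(k)^{\oplus2}\to\PP^1$.

The degeneration is $\C^*$-equivariant with $\rho$ fixed. Since $a-jb>0$ for $0\leq j\leq k$, the cycle spaces remain cones, and the only fixed cycle on the new component is $m$ times the zero section. The fixed locus of the family is $F\times\A^1$. By Lemma \ref{toric}(i), it suffices to prove $\Loc\delta(R')=0$ for the family $R'$ in which every bubble has slope less than 1 and has boundary $f'=0$.

Let $R''$ be $R'$ with these boundary divisors forgotten. The cycles on $R''$ have level $m-1$. Indeed, at a point of multiplicity $m$ in a bubble, $c_j$ would have order at least $j$ and degree at most $j\sigma_0<j$. The cycle would then be $m$ times a section, and would have degree $m$ at the special point, which is excluded. By (H), the discrepancy of $R''$ vanishes, with any descendents at the origins of the bubbles.

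Apply the preceding degeneration to $R''$, with $k=0$. Each bubble acquires a cap $\C^2\times\PP^1$ which carries the descendents. By Lemma \ref{toric}(i), the two theories of the cap give the same series $\mathsf C_{\alpha,\nu}$ with coefficients in $K$. Including the gluing factors in $\mathsf C$, we obtain
\begin{equation}\label{caprel}
\sum_\nu\mathsf C_{\alpha,\nu}\,\Loc\delta(R')_\nu=0
\end{equation}
for all descendent insertions $\alpha$. Here $\nu$ consists of a partition of $m$ for each bubble.

The matrix $\mathsf C$ has a left inverse. Since we expand in $\lambda^{-1}$, it is enough to check this with the Chern classes from $S$ set to 0, and for one bubble. The lowest order term in $q$ pairs monomials in the Chern characters of the universal sheaf at the origin with the Nakajima basis of $H^*_{\C^*}(\Hilb(\C^2,m))$. After inverting $\lambda$, the pairing is perfect, and the monomials span because the tautological classes generate the cohomology \cite{ES}. Hence \eqref{caprel} gives $\Loc\delta(R')=0$. Proposition \ref{pointbubble} is proven. \qed

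\section{Bubbles over curves}\label{curves}

\subsection{Overview}
Let $\Gamma\to S$ be a family of connected nodal curves of genus $g$, with $r$ disjoint nonsingular marked points and an ample line bundle $L$. Let $V\to\Gamma$ be an affine bundle modelled on a vector bundle $N$ of rank 2. The boundary of $V$ consists of the fibers over the marked points. We consider cycles of degree $m$ over $\Gamma$.

\begin{Proposition}\label{curvebubble}
Assume (H). If the invariant of $m$ times a section is at most $\iota_0$, then $\delta(V)=0$.
\end{Proposition}

The invariant in question is $(0,\deg L,0,0)$ if $r>0$, and $(\deg L,\deg L,0,0)$ if $r=0$. Every other cycle has smaller invariant.

\subsection{Curves with boundary}
Suppose $r>0$. We may work over a finite type open substack $\mathfrak B$ of the smooth stack of all such $(\Gamma,L,V)$. An affine bundle with a section is a vector bundle. So the locus of cycles equal to $m$ times a section is the smooth stack $\mathfrak N$ of triples $(\Gamma,L,N)$, and
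$$\dim\mathfrak N=\dim\mathfrak B+\deg N+2-2g.$$
By (H), the discrepancy is the push-forward of a class $\delta'$ on $\mathfrak N$. Its dimension is
$$\dim\mathfrak B+m(\deg N+2-2g-r)+\ell(\mu),$$
which exceeds $\dim\mathfrak N$ by
\begin{equation}\label{excess}
(m-1)(\deg N+2-2g)-mr+\ell(\mu).
\end{equation}
Pull back to the universal vector bundle, and let $\C^*$ scale its fibers. The class $\delta'$ is replaced by its virtual pull-back to the space of sections of $N$. Hence
\begin{equation}\label{locN}
\Loc\delta(N)=\frac{\delta'}{e(R\pi_*N)}\,,
\end{equation}
where $\pi$ is the universal curve. In particular, $\Loc\delta(N)=0$ implies $\delta'=0$.

If $m=1$, then \eqref{excess} is 0, so $\delta'$ is a multiple of the fundamental class of each component of $\mathfrak N$. By \eqref{locN} and deformation invariance, the multiple can be computed on a split bundle over a nonsingular curve. It vanishes by the correspondence for local curves \cite{BP,MPT,OP}.

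Suppose $m\geq2$, and let $p$ be a marked point. For $k\gg0$, the number \eqref{excess} is positive for $N(kp)$. The curve and $L$ are unchanged, so (H) applies as before, and $\delta(N(kp))=0$. Degenerate $\Gamma$ to the normal cone of $p$, placing the twist on the new component. Localizing (F2), we find
$$0=\sum_\nu\mathsf T(k)_{\mu,\nu}\,\Loc\delta(N)_\nu\,.$$
Here $\mathsf T(k)$ is the matrix of $N_p\otimes\OO(k)\to\PP^1$ relative to two fibers, with the gluing factors included. It is the same in both theories by Lemma \ref{toric}(i). Over a point of the base, degeneration gives
$$\mathsf T(k)\,\mathsf T(-k)=\mathsf T(0)=\mathrm{Id},$$
see \cite{BP,OP}. So $\mathsf T(k)$ is invertible as a series in $\lambda^{-1}$. We conclude $\Loc\delta(N)=0$ and $\delta'=0$.

\subsection{Curves without boundary}
Suppose $r=0$. Make the proper surjective base change $\Gamma\to S$. Insert a rational component when the tautological section $p$ meets a node, and pull $V$ back. By (F3), the classes are unchanged.

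Now degenerate to the normal cone of $p$. A cycle on the new component $\C^2\times\PP^1$ is determined by its boundary. The space of cycles is therefore constant in the degeneration, and the discrepancy may be computed on the special fiber. Both pieces of that fiber have a boundary, so all their cycles have $e_0=0$, for any polarization. Since the first entry of $\iota_0$ is positive, their discrepancies vanish by (H). Proposition \ref{curvebubble} follows from (F2). \qed

\section{Proofs of Theorems \ref{main} and \ref{cyc}}\label{proofs}

\subsection{Proof of Theorem \ref{cyc}}
We use induction on the level $m$. At level 0, the cycle is empty and the statement is trivial. By Proposition \ref{descendents}, it suffices to treat level $m$ without descendents. We use a second induction on the maximum $\iota_0$ of $\iota$. If $\iota_0=0$, the level is $m-1$. Otherwise, hypothesis (H) holds.

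Form the magnification $\wt Y\to\wt B$ and the spaces $\wt W\subset\wt\cZ$ of Section \ref{magn}. By Proposition \ref{stratum} and Lemma \ref{triangle}, the cycles of $\wh\cZ$ over the complement of $\wt W$ have level $m$ and $\iota<\iota_0$. So $\delta(\wt Y)$ vanishes off $\wt W$.

On $\wt B_0$, the parameters $t'$ at the double points with a branch of finite slope form a section of a vector bundle. Let $\mathsf e$ be its Euler class. Each $t'$ has weight $b+c>0$, up to sign. Hence the restriction of $\mathsf e$ to $\wt W_0$ is a polynomial in $\lambda$ with invertible leading coefficient. The class $\mathsf e\cdot\ep^![\wt B]$ is supported on the locus where $\ep$ and these $t'$ vanish.

Over that locus, $\wt Y$ is glued from the family $R$ and the bubbles over the connected components of $\Gamma$. Their discrepancies vanish after every base change by Propositions \ref{pointbubble} and \ref{curvebubble}. By (F1) and (F2),
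$$\mathsf e\cdot\ep^!\,\delta(\wt Y)=0.$$
Proposition \ref{stratum} and Lemma \ref{AB} now give $\delta(\wt Y)=0$. Restriction to $\ep\neq0$ gives $\delta(Y)=0$. \qed

\subsection{Proof of Theorem \ref{main}}
Tropical curves of class $\beta$ for $(X,\partial X)$ have finitely many combinatorial types \cite{MR1}. Apply Proposition \ref{exp} to the Chow variety of $X$, with $n$ marked points. Let $B$ be the $n$-fold fiber product over $\mathsf E$ of the interior of the universal expansion. It is smooth of dimension $3n$ and carries a double point family $\wh Y$ with sections $p_1,\ldots,p_n$. The stack $\wh\cZ_\mu$ is proper and Deligne-Mumford. After subdividing $\mathsf E$ further, the contact points define a morphism from $\wh\cZ_\mu$ to the blow-up of $\mathsf{Ev}_\mu$ on which $\eta$ is given.

By Theorem \ref{cyc}, the classes $\mathsf P_\mu$ and $\mathsf G_\mu$ are expansions of one element of $A(\wh\cZ_\mu)\otimes K$. Hence
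\begin{equation}\label{final}
\int_{\mathsf P_\mu}\eta\cdot\prod_ip_i^*\gamma_i\qquad\text{and}\qquad
\int_{\mathsf G_\mu}\eta\cdot\prod_ip_i^*\gamma_i
\end{equation}
are expansions of one element of $K$. We identify these integrals with the two sides of Theorem \ref{main}.

The moduli spaces of Section \ref{classes} over $\wh\cZ$ parameterize transverse pairs and maps on expansions of $X$. The tropical curve of such an object is that of its cycle, with 2-valent vertices added. Conversely, every logarithmic pair or map arises in this way after erasing the vertices at which its cycle is a union of fibers. These spaces are therefore models of the logarithmic moduli spaces of \cite{MR1,Ran}, with the $n$ points added. Two models differ by subdivision of the cone complex of expansions. The obstruction theories are pulled back under subdivision, and the virtual classes push forward to each other \cite{MR1,Ran}. The Nakajima correspondence of the family of expanded boundaries is the strict transform of the usual one, which is the logarithmic correspondence of \cite{MR2}.

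On the stable pairs side, the space with $n$ points is a logarithmic modification of the $n$-fold fiber product of the universal expansion. The universal sheaves are pulled back, with no higher Tor by transversality. The projection formula turns the first integral in \eqref{final} into the stable pairs series with insertion $\prod\tau_{\alpha_i-1}(\gamma_i)$.

On the stable maps side, a block $S$ of \eqref{bar} forces the points $p_i$ for $i\in S$, and the $\ell(\wh\alpha)$ markings, to coincide in the expansion. Integration over the $p_i$ gives $\prod_{i\in S}\gamma_i$ supported on the logarithmic diagonal. The tangent bundle of the interior of an expansion is the pull-back of $T_X(-\log\partial X)$. So the second integral is the Gromov-Witten series with insertion \eqref{bar}, the signs being those of the K\"unneth decomposition.

The correspondence follows. Finally, $\mathsf Z_{\mathsf P}$ lies in $\Q((q))$ and is the expansion of an element of $K$, so it lies in $\Q(q)$. \qed

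\end{document}
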